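\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}
\usepackage[T1]{fontenc}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbf{G}_{\mathrm m}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\uU}{\mathbf{U}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sU}{\mathscr{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\HH}{\mathrm{H}^1_{\mathrm{\acute et}}}
\newcommand{\ol}[1]{\overline{#1}}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{cnj}[thm]{Conjecture}
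\newtheorem{que}[thm]{Question}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[Rationally Isomorphic Torsors]{Rationally Isomorphic Torsors of
Bruhat--Tits Group Schemes over Regular Local Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bayer-Fluckiger and First asked whether the Grothendieck--Serre conjecture over
Dedekind rings extends to parahoric group schemes. We show that it does not, even
for special orthogonal groups over $\mathbb{R}[[t]]$. For simply connected groups, we
prove that it does extend, in every dimension, to twisted forms of parahoric group
schemes along a regular divisor. The proof makes the group scheme constant by adjoining
variables. The same device gives the Grothendieck--Serre conjecture for all reductive
groups over the ramified regular local rings in which $p=ux^e$, with $u$ a unit, $x$ a
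regular parameter and $p\nmid e$.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Let $R$ be a regular local ring and let $K$ be its field of fractions. The central
problem about torsors over $R$ is the following.

\begin{cnj}[Grothendieck, Serre]\label{CJ:GS}
If $G$ is a reductive group scheme over $R$, then two $G$-torsors which are isomorphic
over $K$ are isomorphic over $R$.
\end{cnj}

This is known when $\dim R=1$ (Nisnevich; see Guo \cite{Gu1}) and when $R$ contains a
field (Fedorov and Panin \cite{FP,Pa}). Liu \cite{Li} recently proved it for all rings
that are geometrically regular over a Dedekind ring, following work of
\v{C}esnavi\v{c}ius, Fedorov, Guo and Liu \cite{Ce,CF,GL}. For other ramified rings, the
recent results concern particular groups: quasi-split groups in dimension two
\cite{Gu2}, and special orthogonal groups when $2$ is invertible \cite{Tu}.

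\medskip

Reductivity is not always needed. Extending a theorem of Auel, Parimala and Suresh
\cite{APS} on mildly degenerate quadratic forms, Bayer-Fluckiger and First
\cite[Th.~5.3]{BF} proved the same injectivity for unitary groups of hereditary orders
over semilocal Dedekind domains. They recognized these groups as Bruhat--Tits group
schemes and were led to ask:

\begin{que}[{\cite[Qu.~6.4]{BF}}]\label{QU:BF}
Let $\sG$ be a group scheme with reductive generic fiber over a semilocal Dedekind
domain $R$ with perfect residue fields. Is $\HH(R,\sG)\to\HH(K,\sG)$ injective if $\sG$
is {\rm(a)} the stabilizer of a point of the building, or {\rm(b)} parahoric?
\end{que}

Part (a) fails in general \cite{BFH}. Zidani \cite{Zi1,Zi2} obtained a positive answer
for simply connected groups, and recorded in \cite{Zi2} that no counterexample to (b)
was known over henselian rings. (A related approximation problem for tori over global
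fields is solved in \cite{Zi3}.) All these results are confined to dimension one.

\medskip

Our main result is a theorem of Grothendieck--Serre type for Bruhat--Tits group schemes
in arbitrary dimension. Let $V$ be a discrete valuation ring with uniformizer $\pi$ and
perfect residue field, and let $\sP$ be a parahoric group scheme over $V$. A \emph{form}
of $\sP$ over a $V$-algebra is a twist of $\sP$ by a torsor under a smooth affine
$V$-group acting on $\sP$. Such a form is reductive away from the divisor $\pi=0$, and
in general it is not reductive along it.

\begin{thm*}[cf.\ Th.~\ref{TH:main}]
Assume that the generic fiber of $\sP$ is semisimple and simply connected. Let $R$ be a
noetherian local ring which is geometrically regular over $V$, with $\pi\notin R^\times$.
Then $\HH(R,\sG)\to\HH(K,\sG)$ is injective for every form $\sG$ of $\sP$ over $R$.
\end{thm*}

The theorem applies to any regular divisor in a regular local ring containing a field,
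and to the divisor $p=0$ in an unramified regular local ring of mixed characteristic.
The group may be anisotropic, exceptional or wildly ramified, and the residue field of
$R$ is arbitrary.

Simple connectedness cannot be dropped, because Question~\ref{QU:BF}(b) has a negative
answer.

\begin{thm*}[cf.\ Th.~\ref{TH:counter}]
For every $m\geq3$, there is a parahoric group scheme over $\mathbb{R}[[t]]$, with
absolutely simple generic fiber of type $D_m$, which has a nontrivial torsor that is
trivial over $\mathbb{R}((t))$.
\end{thm*}

The generic fiber is the special orthogonal group of a hermitian form. Hence the
positive answer to (b) for such groups, which is announced without proof after
\cite[Qu.~6.4]{BF}, does not hold. The results proved in \cite{BF} are not affected.

\medskip

The first step toward the main theorem is the observation that a twisted group scheme
descends to a discrete valuation ring once enough variables are adjoined to $R$
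(Lemma~\ref{LM:constant}). Adjoining a variable can also remove ramification from $R$
itself. In this way Liu's theorem yields ramified cases of Conjecture~\ref{CJ:GS} for
all groups and in all dimensions.

\begin{thm*}[cf.\ Th.~\ref{TH:tame}]
Let $(R,\fm)$ be a regular local ring of residue characteristic $p$ in which $p=ux^e$,
with $u\in R^\times$, $x\in\fm\setminus\fm^2$ and $p\nmid e$. Then
Conjecture~\ref{CJ:GS} holds for every reductive group scheme over $R$.
\end{thm*}

We do not settle Conjecture~\ref{CJ:GS} for general ramified rings. Nor do we treat
group schemes which degenerate along divisors with crossings, or along horizontal
divisors in mixed characteristic.

\medskip

The proof of the main theorem follows the route through the projective line laid out in
\cite{CTO,FP,Ce,CF}, and several of its tools are borrowed. Lemma~\ref{LM:constant}
rests on the classical construction of versal torsors. Lemma~\ref{LM:dilation} is a
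version of Liu's dilation lemma \cite[Lm.~3.3]{Li}, which goes back to Quillen
\cite{Qu}, and the idea of interpolating between the two ends of a partial family is
also Liu's. Factoring gluing data along a divisor into unipotent elements is in the
spirit of Fedorov \cite{Fe}. Modification along an \'etale multisection comes from
\cite{FP}, pulling back along a self-map of $\PP^1$ is used in \cite{CF}, and the
treatment of finite residue fields is Panin's \cite{Pa}.

The arguments of \cite{CF,Li} extend torsors across subsets of codimension two, and
they split the group over a finite \'etale cover. Neither step is at hand for parahoric
group schemes. We replace both by a single extension principle
(Lemma~\ref{LM:extension}), in which homotopies are used only away from $\pi=0$.

\medskip

Section~\ref{SE:parahoric} collects facts about forms of parahoric group schemes, and
Section~\ref{SE:framed} introduces framed torsors. Section~\ref{SE:line} contains the
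main work, on torsors over open subsets of the projective line. The three theorems
above are proved in Sections~\ref{SE:main}, \ref{SE:tame} and~\ref{SE:counter}.

\section{Forms of Parahoric Group Schemes}\label{SE:parahoric}

Group schemes are smooth and affine, and torsors are right torsors for the \'etale
topology. For a local ring $(R,\fm)$, we write $\kappa$ for the residue field and
$R(t_1,\dots,t_n)$ for the localization of $R[t_1,\dots,t_n]$ at the prime generated by
$\fm$. For an $R$-scheme $S$, we write $S_\pi$ for the closed subscheme $\pi=0$ and
$S_\kappa$ for the closed fiber.

\subsection{The Setting}\label{SS:setting}

\emph{In Sections~\ref{SE:parahoric}--\ref{SE:main}, unless stated otherwise:}
\begin{itemize}
\item $V$ is a discrete valuation ring (DVR) with uniformizer $\pi$ and perfect residue
field $k$;
\item $\sP$ is a parahoric group scheme over $V$ whose generic fiber is semisimple and
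simply connected;
\item $(R,\fm)$ is a noetherian local $V$-algebra, flat with geometrically regular
fibers, with $\pi\in\fm$ and with fraction field $K$;
\item $\sG=T\times^H\sP$, where $H$ is a $V$-group acting on $\sP$ by group
automorphisms and $T$ is an $H$-torsor over $R$.
\end{itemize}
The rings $R$ and $R/\pi$ are then regular.

The pairs consisting of an $H$-torsor $T$ and a $(T\times^H\sP)$-torsor are the same as
$(\sP\rtimes H)$-torsors. Hence the twist of $\sG$ by a $\sG$-torsor is again a form of
$\sP$.

Since $k$ is perfect, the unipotent radical of $\sP_k$ is defined and split over $k$,
and $H_k$ preserves it. So $\sG_{R/\pi}$ has a reductive quotient $\ol\sG$, and the
kernel of $\sG_{R/\pi}\to\ol\sG$ has split unipotent fibers.

\medskip

We shall use the one-dimensional case of the main theorem.

\begin{thm}[Zidani \cite{Zi1,Zi2}]\label{TH:DVR}
Let $O$ be a DVR, whose residue field need not be perfect, and let $\sG$ be a parahoric
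group scheme over $O$. Assume that its generic fiber is semisimple, simply connected,
and quasi-split over the strict henselization. Then every generically trivial
$\sG$-torsor over $O$ is trivial.
\end{thm}

This applies to our $\sG$ over $O=R_{(\pi)}$. Indeed, the generic fiber of $\sP$ is
quasi-split over the strict henselization of $V$ \cite[5.1.1]{BT}. The construction of
parahoric group schemes in \cite[\S4.6]{BT} commutes with the extension $V\to O$, which
has ramification index one and a separable residue extension. Finally, $\sG_O$ is
\'etale-locally isomorphic to $\sP_O$.

\subsection{Embeddings into the Affine Line}\label{SS:embed}

In this subsection $R$ can be any noetherian local ring. Recall that a finite subscheme
of a smooth $\kappa$-curve embeds into $\A^1_\kappa\setminus\{0,1\}$ when $\kappa$ is
infinite. When $\kappa$ is finite, it embeds into a given open subset of $\A^1_\kappa$
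as soon as its reduced subscheme does.

\begin{lem}\label{LM:embed}
Let $W$ be an affine quasi-finite $R$-scheme and let
$\iota:W_\kappa\to\A^1_\kappa\setminus\{1\}$ be a closed immersion. There are a finite
$R$-scheme $\ol W$ containing $W$ as an open subscheme, and a morphism
$\phi:\ol W\to\A^1_R$ which extends $\iota$ and maps $\ol W_\kappa\setminus W_\kappa$ to
$1$.

Moreover, for every open $W'\subseteq W$ containing $W_\kappa$, there is a closed subset
$B\subseteq\phi(\ol W)$, disjoint from $\iota(W_\kappa)$, such that over
$\A^1_R\setminus B$ the map $\phi$ is a closed immersion with source contained in $W'$.
\end{lem}

\begin{proof}
Zariski's Main Theorem gives $\ol W$. The subscheme $W_\kappa$ is open and closed in
$\ol W_\kappa$, so we can lift to $\ol W$ the function equal to $\iota$ on $W_\kappa$ and
to $1$ on the rest of $\ol W_\kappa$. The resulting map $\phi$ is finite. Let $B$ be the
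union of $\phi(\ol W\setminus W')$ and the support of the cokernel of
$\cO_{\A^1_R}\to\phi_*\cO_{\ol W}$. By Nakayama's Lemma, $B$ does not meet
$\iota(W_\kappa)$.
\end{proof}

\subsection{A Splitting Multisection}

The group $\sG$ is not assumed to acquire a convenient structure over a finite \'etale
cover of $R$. The next lemma gives a cover which is finite only modulo $\pi$.

\begin{lem}\label{LM:multisection}
There is an \'etale $R$-scheme $Z_1=\Spec R_1$ with the following properties.
\begin{enumerate}[{\rm(a)}]
\item $\Spec R_1/\pi$ is connected and finite over $R/\pi$, of some degree $N\geq1$.
\item $Z_1$ is a locally closed subscheme of $\A^1_R$. Its closure $\ol Z_1$ is finite
over $R$ and disjoint from the zero section.
\item $\sG_{R_1}$ contains a split torus $\sS$ and subgroups $\sU^\pm$ which are affine
spaces as schemes. Modulo $\pi$, the torus $\sS$ maps isomorphically onto a maximal
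torus of $\ol\sG$, and $\sU^\pm$ map onto the unipotent radicals $\ol\sU{}^\pm$ of two
opposite Borel subgroups containing that torus. The maps $\sU^\pm\to\ol\sU{}^\pm$ are
surjective on points with values in any field.
\item For every cocharacter $\mu$ of $\sS$, there is a morphism of schemes
$\Gm\times\A^1\to\sG$ over $R_1[1/\pi]$ which equals $\mu$ on $\Gm\times\{0\}$ and $1$ on
$\Gm\times\{1\}$.
\end{enumerate}
\end{lem}

\begin{proof}
We first find the data in (c) and (d) for $\sP$ over the strict henselization of $V$.
There the generic fiber $G$ is quasi-split, and $\sP$ is attached to a point in the
apartment of a maximal split torus $S$. Let $\sS$ be the closure of $S$, and let
$\sU^\pm$ be the closures of the unipotent radicals of two opposite Borel subgroups
containing $S$. All assertions of (c) but the last are in \cite[\S4.6]{BT}. The kernel
of $\sU^\pm\to\ol\sU{}^\pm$ is the subgroup of the unipotent radical of the special
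fiber which is contracted by a suitable regular cocharacter of $\sS$. It is therefore
smooth, connected and unipotent, hence split, and the last assertion follows.

As $G$ is simply connected, the sums of the Galois orbits of simple coroots form a basis
of the cocharacter group of $S$. Each such sum is the restriction to the diagonal torus
of a homomorphism $\SL_2\to G$, which factors through a Weil restriction of $\SL_2$ or
$\mathbf{SU}_3$. The matrix $\mathrm{diag}(a,a^{-1})$ is a product of elementary matrices
with entries in $\Z[a^{\pm1}]$. Multiplying these entries by $1-w$, where $w$ is the
coordinate of $\A^1$, proves (d). All these data descend to an \'etale $V$-algebra
$V_1$ with $V_1/\pi$ a field.

Over the normal local ring $R/\pi$, the torsor $T$ is split by a finite \'etale cover.
Indeed, this holds for the component group of $H_k$, for its reductive quotient
\cite[XXIV, 4.1]{SGA3} and for its split unipotent radical. Choose such a cover
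$\ol R_1$ which is connected and contains $V_1/\pi$. We may assume that
$\Spec(\ol R_1\otimes\kappa)$ embeds into $\A^1_\kappa\setminus\{0,1\}$. For finite
$\kappa$, this is achieved by composing with a local \'etale extension of large prime
degree, which makes all residue degrees large while the number of points stays bounded.

Lift $\ol R_1$ to an \'etale $R$-algebra $R_1$. The scheme $T\times_VV_1$ is smooth and
affine over $R$ and has an $\ol R_1$-point. After replacing $R_1$ by an \'etale
neighborhood of $\ol R_1$, that point lifts to $R_1$ \cite[Tags 04D1, 07M7]{SP}. This
gives (a), (c) and (d). Lemma~\ref{LM:embed} gives (b), after shrinking $\Spec R_1$
around $\Spec\ol R_1$.
\end{proof}

\section{Framed Torsors}\label{SE:framed}

\subsection{Definitions and Gluing}

Let $S$ be a scheme over which $\sG$ is defined, and let $Z\subseteq S$ be a closed
subset with retrocompact complement. A \emph{torsor framed off $Z$} is a $\sG$-torsor
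$\cE$ on $S$ together with a section $e$ of $\cE$ over $S\setminus Z$, called its
\emph{framing}. Isomorphisms are required to respect framings. The framed torsor is
\emph{trivial} if $e$ extends to $S$. Framed torsors pull back along arbitrary
morphisms.

A \emph{contraction} of a framed torsor $\cE$ is a torsor $\cQ$ on $\A^1_S$, framed off
$\A^1_Z$, whose fiber $\cQ(0)$ is isomorphic to $\cE$ and whose fiber $\cQ(1)$ is
trivial. Note that the set $Z$ does not move during a contraction.

We use the following gluing theorem \cite{MB}. Let $S'\to S$ be a flat affine morphism of
noetherian schemes which is an isomorphism over a closed subscheme with support $Z$.
Then
\begin{equation}\label{EQ:glue}
\text{pullback is an equivalence between framed torsors on $S$ and on $S'$.}
\end{equation}
By descent, the same holds for an \'etale morphism which is an isomorphism over $Z$.
Applying this over $\A^1$, we see that contractions correspond as well.

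\begin{lem}[cf.\ {\cite[Lm.~3.3]{Li}}]\label{LM:dilation}
Let $\cE$ be a framed torsor over a noetherian ring $A$, let $f\in A$, and let $\cQ$ be a
framed torsor over $A_f[w]$ with $\cQ(0)\cong\cE_{A_f}$. There is $n$ such that for
every $a\in f^nA$, the framed torsor $\cQ(a)$ extends to a framed torsor over $A$ which
is isomorphic to $\cE$ over $A/f$.
\end{lem}

\begin{proof}
Put $A'=A\times_{A_f}A_f[w]$, where $w\mapsto0$. Milnor patching holds for torsors and
their sections \cite[Pr.~3.1]{Li}, and the formation of $A'$ commutes with localization
in $A$. So $\cE$ and $\cQ$ glue to a framed torsor over $A'$. Now
$A'=\varinjlim_jA[w_j]$, with $w_j=f^{-j}w$ and transition maps $w_j\mapsto fw_{j+1}$.
Hence the glued framed torsor descends to some $A[w_j]$. Take $n=j+1$, write $a=f^nb$,
and substitute $w_j=fb$.
\end{proof}

\subsection{Contractions in Codimension One}

\begin{lem}\label{LM:contract}
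Let $X$ be a regular integral noetherian $V$-scheme and let $\sG$ be a form of $\sP$
over $X$. Let $Z\subset X$ be a divisor none of whose generic points lies in $X_\pi$,
and let $\cE$ be a torsor framed off $Z$. Then there is a closed subset $Y\subseteq Z$,
of codimension at least $2$ in $X$, such that $\cE$ has a contraction over
$X\setminus Y$.
\end{lem}

\begin{proof}
Let $\zeta$ be a generic point of $Z$. The element $\pi$ is invertible in the DVR
$\cO_{X,\zeta}$. So this ring contains a field, and its completion has the form
$\ell[[\varpi]]$. Over $\ell[[\varpi]]$, the group $\sG$ is semisimple and simply
connected. By Hensel's Lemma it is isomorphic to $G\times_\ell\ell[[\varpi]]$, where $G$
is its closed fiber. By Theorem~\ref{TH:DVR}, the torsor $\cE$ has a section $e_\zeta$
over $\ell[[\varpi]]$. Write $e=e_\zeta g$ with $g\in G(\ell((\varpi)))$.

Let $G^+\subseteq G(\ell((\varpi)))$ be generated by the points of the unipotent radicals
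of the parabolic subgroups. Then
\[
G(\ell((\varpi)))=G(\ell[[\varpi]])\cdot G^+ .
\]
For the isotropic simple factors this is \cite[Lm.~4.5]{Gi2}. For the anisotropic ones,
every point is integral by the Bruhat--Tits--Rousseau theorem. After changing $e_\zeta$,
we may thus assume that $g\in G^+$. Unipotent radicals of parabolic subgroups are affine
spaces, so there is $g(w)\in G(\ell((\varpi))[w])$ with $g(0)=g$ and $g(1)=1$.

The trivial torsor over $\ell[[\varpi]][w]$, framed by $g(w)$, is a contraction of $\cE$.
By \eqref{EQ:glue}, it descends to $\cO_{X,\zeta}$. It then spreads out to a
neighborhood of $\zeta$ which meets no other component of $Z$. Over $X\setminus Z$ all
framed torsors are canonically trivial. So the contractions obtained for the various
$\zeta$ glue with the trivial one over $X\setminus Z$.
\end{proof}

\section{Torsors over Open Subsets of the Projective Line}\label{SE:line}

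Call $(U,Z,Y,\cE)$ \emph{admissible} if:
\begin{itemize}
\item $U\subseteq\PP^1_R$ is open and contains the sections $0$ and $\infty$;
\item $Z\subset U$ is closed and disjoint from the section $\infty$;
\item $Y\subseteq Z$ is closed, is finite over $R$, and contains $Z_\pi$;
\item $\cE$ is a $\sG$-torsor on $U$, framed off $Z$, which has a contraction over
$U\setminus Y$.
\end{itemize}
The closure $\ol Z$ of $Z$ in $\PP^1_R$ misses $\infty$, so it is finite over $R$. The
set $Z$ itself need not be finite over $R$. However, $Z_\pi=Y_\pi$ is. Using the
framing, the restriction of $\cE$ to $U_\pi$ therefore extends to a torsor on
$\PP^1_{R/\pi}$, which we denote by $\cE_\pi$.

The goal of this section is to prove:

\begin{prp}\label{PR:line}
If $(U,Z,Y,\cE)$ is admissible, then $\cE|_0$ is trivial.
\end{prp}

\subsection{The Extension Principle}

\begin{lem}\label{LM:extension}
If $(U,Z,Y,\cE)$ is admissible, then there is a $\sG$-torsor $\cF$ on $\PP^1_R$ such
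that $\cF|_0\cong\cE|_0$, the torsor $\cF|_\infty$ is trivial, and the restriction of
$\cF$ to $\PP^1_{R/\pi}$ is isomorphic to $\cE_\pi$.
\end{lem}

\begin{proof}
Let $Z^+\subset\A^1_R=\Spec R[t]$ be the scheme-theoretic union of $\ol Z$ and the zero
section $0_R$. Let $A$ be the completion of $R[t]$ along $Z^+$. In $\Spec A$, let
$P=Y\cup0_R$ and let $B$ be the preimage of $\PP^1_R\setminus U$. These are disjoint
closed subsets, and
\[
Z^+_\pi=P_\pi\sqcup(Z^+\cap B)_\pi
\]
because $Z_\pi\subseteq Y$. The ring $A/\pi$ is complete along $Z^+_\pi$, so this
decomposition lifts to a decomposition $\Spec A/\pi=W_0\sqcup W_1$ into open and closed
subschemes. Every closed point of $\Spec A$ lies in $Z^+_\pi$. Hence $P\cup W_0$ and
$B\cup W_1$ have no closed point in common, and so they are disjoint.

Choose $f,h\in A$ with $f+h=1$, such that $f$ vanishes on the subschemes $Y$, $0_R$ and
$W_0$, and $h$ vanishes on $B$ and $W_1$. Then $\Spec A_h$ maps into $U$, and
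$\Spec A_{fh}$ maps into $U\setminus Y$. Thus $\cE$ is defined over $A_h$ and has a
contraction $\cQ$ over $A_{fh}$. All framings are taken off the preimage of $\ol Z$.

We apply Lemma~\ref{LM:dilation} twice. Over $A_h$, we apply it to $f$, $\cE$ and
$\cQ(w)$. Over $A_f$, we apply it to $h$, the trivial framed torsor and $\cQ(1-w)$. Let
$n$ be large enough for both, and choose $a\in f^nA$ with $1-a\in h^nA$. Then $\cQ(a)$
extends from $A_{fh}$ to $A_h$ and to $A_f$. The two extensions glue to a framed torsor
over $A$ which is isomorphic to $\cE$ over $A/f$ and is trivial over $A/h$. By
\eqref{EQ:glue}, it is the pullback of a torsor $\cF$ on $\PP^1_R$ framed off $\ol Z$.

The framing trivializes $\cF|_\infty$. As $f$ vanishes on $0_R$, we have
$\cF|_0\cong\cE|_0$. Finally, as a framed torsor, $\cF$ is isomorphic to $\cE$ over $W_0$
and is trivial over $W_1$. The same is true of $\cE_\pi$, since $W_1$ does not meet
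$Z_\pi$. The last assertion follows from \eqref{EQ:glue} applied over $R/\pi$.
\end{proof}

\subsection{Proof of Proposition~\ref{PR:line}}

Let $Z_1=\Spec R_1$, $N$, $\sS$ and $\sU^\pm$ be as in Lemma~\ref{LM:multisection}. Write
$R_1\otimes_R\kappa=\prod_j\ell_j$, where the $\ell_j$ are fields. The closed fiber of
$Z_1$ is a divisor $y=\sum_jy_j$ of degree $N$ on $\PP^1_\kappa$. Let $\ol\cE$ be the
$\ol\sG$-torsor on $\PP^1_{R/\pi}$ induced by $\cE_\pi$.

\medskip
\noindent\emph{Step 1: The degree.}
The torsor $\ol\cE_\kappa$ on $\PP^1_\kappa$ is generically trivial, and $\ol\sG_\kappa$
is reductive. By \cite[Cor.~3.10]{Gi1}, it is induced from $\cO(1)$ by a cocharacter
$\lambda$ of $\ol\sG_\kappa$. Over $\ell_j$, this cocharacter is conjugate to a
cocharacter $\lambda_j$ of $\sS$.

The class of $\lambda_j$ modulo the coroot lattice of $\ol\sG$ is the degree of the
fiber of $\ol\cE_{R_1/\pi}$ at the point $y_j$. The degree is locally constant in
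families (see \cite{DS}), and $\Spec R_1/\pi$ is connected. Hence there is a single
cocharacter $\mu$ of $\sS$ such that
\begin{equation}\label{EQ:mu}
\lambda_j\equiv\mu\quad\text{modulo the coroot lattice of $\ol\sG$, for all $j$.}
\end{equation}

\medskip
\noindent\emph{Step 2: We may assume that $\ol Z_1\subset U\setminus Z$ and that
$\ol\cE_\kappa$ is induced from $\cO(ry)$ by $\lambda$, for some $r\geq1$.}

The function $t$ is invertible on the finite $R$-scheme $\ol Z_1$. So some monic
$\Phi\in R[t]$ with $\Phi(0)\in R^\times$ vanishes on $\ol Z_1$. Choose $r$ with
$rN>\deg\Phi$. Then $t^{rN}/\Phi(t)$ defines a finite endomorphism of $\PP^1_R$ of degree
$rN$. It fixes $0$ and $\infty$, and it maps $\ol Z_1$ to $\infty$. Pulling back
$(U,Z,Y,\cE)$ along it preserves admissibility and does not change $\cE|_0$.

\medskip
\noindent\emph{Step 3: A correcting loop.}
The completion of $\A^1_R$ along $Z_1$ is $R_1[[\tau]]$, where $\tau$ is the difference
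between $t$ and its value on $Z_1$. By Step~2, the torsor $\ol\cE_\kappa$ has a section
$b$ over $\PP^1_\kappa\setminus y$, and sections $b_j$ over $\ell_j[[\tau]]$, such that
$b=b_j\lambda(\tau)^r$. The framing $e$ is defined at $y_j$, so its image in
$\ol\cE_\kappa$ is $b_jc_j$ for some $c_j\in\ol\sG(\ell_j[[\tau]])$. Put
\[
g_j=c_j^{-1}\lambda(\tau)^{-r}c_j\in\ol\sG(L_j),\qquad L_j=\ell_j((\tau)).
\]
The subgroup of $\ol\sG(L_j)$ generated by $\ol\sU{}^\pm(L_j)$ is normal, has abelian
quotient, and contains $\alpha^\vee(L_j^\times)$ for every coroot $\alpha^\vee$. By
\eqref{EQ:mu}, it contains $\mu(\tau)^rg_j$.

The map $R_1((\tau))\to\prod_jL_j$ is surjective. So by
Lemma~\ref{LM:multisection}(c), there is an element
\[
g=\mu(\tau)^{-r}u_1\cdots u_m\in\sG(R_1((\tau))),\qquad u_i\in\sU^\pm(R_1((\tau))),
\]
whose image in $\ol\sG(L_j)$ is $g_j$ for every $j$. By Lemma~\ref{LM:multisection}(c)
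and (d), there is also
\[
g(w)\in\sG\big(R_1((\tau))[1/\pi][w]\big)\quad\text{with}\quad g(0)=g,\quad g(1)=1.
\]

\medskip
\noindent\emph{Step 4: We may assume that $\ol\cE_\kappa$ is trivial.}
Put
\[
U'=U\setminus(\ol Z_1\setminus Z_1),\qquad Z'=Z\sqcup Z_1,\qquad Y'=Y\sqcup(Z_1)_\pi .
\]
Using \eqref{EQ:glue}, let $\cE'$ be the torsor on $U'$, framed off $Z'$, which agrees
with $\cE$ on $U'\setminus Z_1$ and which has a section $e_1$ over $R_1[[\tau]]$ with
$e=e_1g$.

The contraction of $\cE$ and the element $g(w)$ together define a contraction of $\cE'$
over $U'\setminus Y'$. The set $Y'$ is finite over $R$ by
Lemma~\ref{LM:multisection}(a). Thus $(U',Z',Y',\cE')$ is admissible, and
$\cE'|_0=\cE|_0$. Near $y_j$ we have
\[
b=e\,c_j^{-1}\lambda(\tau)^r=e_1\,g_j\,c_j^{-1}\lambda(\tau)^r=e_1c_j^{-1}.
\]
So $b$ extends to a global section of $\ol{\cE'}_\kappa$. We replace $\cE$ by $\cE'$.

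\medskip
\noindent\emph{Step 5: Conclusion.}
Let $\cF$ be given by Lemma~\ref{LM:extension}. By Step~4, its closed fiber reduces to
the unipotent radical of $\sG_\kappa$. That group is split and
$\mathrm{H}^1(\PP^1_\kappa,\cO)=0$, so $\cF_\kappa$ is trivial.

By smoothness and the same vanishing, a section of $\cF_\kappa$ lifts compatibly modulo
all powers of $\fm$. By Grothendieck's existence theorem, $\cF$ is trivial over
$\PP^1_{\hat R}$, where $\hat R$ is the completion of $R$. Since $\sG$ is affine, we have
$\sG(\PP^1_A)=\sG(A)$ for every $R$-algebra $A$. Faithfully flat descent along
$R\to\hat R$ now shows that $\cF$ is pulled back from $R$. Therefore
$\cE|_0\cong\cF|_0\cong\cF|_\infty$ is trivial. \qed

\subsection{Smooth Curves and Adjunction of Variables}

\begin{cor}\label{CR:curve}
Let $C$ be a smooth affine $R$-curve with a section $s$. Let $Y\subseteq Z\subset C$ be
closed subsets such that $Z$ is quasi-finite over $R$, and $Y$ is finite over $R$ and
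contains $Z_\pi$. Let $\cE$ be a $\sG$-torsor on $C$, framed off $Z$, which has a
contraction over $C\setminus Y$. If $\kappa$ is finite, assume also that the reduced
closed fiber of $Z\cup s$ embeds into $\A^1_\kappa\setminus\{1\}$. Then $s^*\cE$ is
trivial.
\end{cor}

\begin{proof}
Let $W\subset C$ be defined by the square of the ideal of $Z\cup s$. By \ref{SS:embed},
there is a closed immersion $\iota:W_\kappa\to\A^1_\kappa\setminus\{1\}$. Take $\phi$ as
in Lemma~\ref{LM:embed}, and lift $\phi|_W$ to a morphism $\psi:C\to\A^1_R$. This
morphism is \'etale at the points of $W_\kappa$, because it embeds their first-order
neighborhoods in $C_\kappa$.

Let $C'\subseteq C$ be the \'etale locus of $\psi$. Take $B$ as in Lemma~\ref{LM:embed}
for $W'=W\cap C'$, and put $U=\PP^1_R\setminus B$. Then $Z\cap\psi^{-1}(U)$ lies in $C'$
and maps isomorphically onto a closed subscheme $Z'$ of $U$ which misses $\infty$. This
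provides a section of the separated \'etale map $C'\cap\psi^{-1}(Z')\to Z'$, and the
image of that section is open and closed. After shrinking $C'$, we thus obtain an
\'etale map $C'\to U$ which is an isomorphism over $Z'$.

The open set $C'$ still contains $W_\kappa$, and hence contains $Y$ and $s$. After a
translation, we have $\psi\circ s=0$. By \eqref{EQ:glue}, the framed torsor $\cE$ and its
contraction descend from $C'$ to $U$. Now apply Proposition~\ref{PR:line}.
\end{proof}

\begin{cor}\label{CR:variables}
A $\sG$-torsor $E$ over $R$ which becomes trivial over $R(t_1,\dots,t_n)$ is trivial. The
same holds when $R$ is any noetherian local ring and $\sG$ is reductive.
\end{cor}

\begin{proof}
By induction we may assume that $n=1$. Then $E$ has a section over
$\PP^1_R\setminus Z_0$, for some closed $Z_0$ which is finite over $R$ and contains the
zero section. If $\kappa$ is infinite, some $R$-point of $\PP^1_R$ avoids $Z_0$ and we
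are done. Suppose that $\kappa$ is finite.

Choose an affine open $C_0\subset\PP^1_R$ containing $Z_0$, and a large integer $m$. By
the Chinese Remainder Theorem, there is a monic $\Phi\in\cO(C_0)[v]$ of degree $m$ with
two properties. Along the zero section it equals $v\Phi_0(v)$, where $\Phi_0$ is
irreducible modulo $\fm$. At each of the other closed points of $Z_0$ it is irreducible.

Invert the discriminant of $\Phi$ on $C_0$, and let $C\to C_0$ be the finite \'etale
cover $\Phi=0$. It has a section $s$ over $0$, given by $v=0$. Let $Z$ be the preimage of
$Z_0$. The closed fiber of $Z$ consists of one rational point and boundedly many points
of degree at least $m-1$. For large $m$, it therefore embeds into
$\A^1_\kappa\setminus\{1\}$. Apply Corollary~\ref{CR:curve} to $E_C$ with $Y=Z$; the
condition on contractions is then vacuous.

In the reductive case, the construction in the proof of Corollary~\ref{CR:curve}, with
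$Y=Z$, gives a torsor on an open subset of $\PP^1_R$ which is framed off a finite subset.
It extends to a torsor on $\PP^1_R$ which is $E$ along $0$ and is trivial along $\infty$.
For a reductive group over a local ring, any two sections of $\PP^1$ pull a torsor back
to isomorphic torsors (see \cite{CF} or \cite[Th.~2.3]{Li}). So $E$ is trivial.
\end{proof}

\section{The Main Theorem}\label{SE:main}

We keep the setting of~\ref{SS:setting}.

\begin{thm}\label{TH:main}
The map $\HH(R,\sG)\to\HH(K,\sG)$ is injective.
\end{thm}

\subsection{Making the Group Constant}

\begin{lem}\label{LM:constant}
Let $X$ be a smooth affine $V$-scheme, let $x\in X_\pi$ and put $R=\cO_{X,x}$. Let $T$ be
an $H$-torsor over $R$. There are variables $t_1,\dots,t_N$ and a DVR $V'$ with
uniformizer $\pi$, with $V\subseteq V'\subseteq R(t_1,\dots,t_N)$, such that:
\begin{enumerate}[{\rm(i)}]
\item $R(t_1,\dots,t_N)$ is a local ring of a smooth affine $V'$-scheme;
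\item over $R(t_1,\dots,t_N)$, the torsor $T$ is pulled back from $V'$.
\end{enumerate}
\end{lem}

\begin{proof}
Embed $H$ as a closed subgroup of $\GL_n$ over $V$. The quotient $M=\GL_n/H$ is a scheme
\cite[Th.~4.C]{An}. It is smooth over $V$, with geometrically integral fibers. The
$\GL_n$-torsor induced by $T$ is trivial over $R$. So after shrinking $X$, the torsor $T$
is the pullback of the $H$-torsor $\GL_n\to M$ along a morphism $c:X\to M$. Consider
\[
\rho:\GL_n\times_VX\to M,\qquad \rho(g,\xi)=g\cdot c(\xi).
\]
Left multiplication by $g$ identifies the pullback of $\GL_n\to M$ along $\rho$ with the
pullback of $T$ along the projection to $X$.

The morphism $\rho$ is smooth. Indeed, over the smooth cover $T\to X$, the map
$(\rho,\mathrm{pr}_X)$ becomes isomorphic to the smooth map
$\GL_n\times_VT\to M\times_VT$.

Let $\eta$ be the generic point of $\GL_n\times x$. Its local ring is
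$R(t_1,\dots,t_N)$, with $N=n^2$. The group $\GL_n$ acts transitively on $M$, so
$\rho(\eta)$ is the generic point of $M_k$. Take $V'=\cO_{M,\rho(\eta)}$.
\end{proof}

\subsection{Proof of Theorem~\ref{TH:main}}

We shall use the following presentation lemma. The case $Z=\emptyset$ is
\cite[Pr.~4.1]{Ce}.

\begin{lem}[{\cite[\S2]{CF}}]\label{LM:presentation}
Let $X$ be smooth and affine of pure relative dimension $d>0$ over a DVR $V'$, and let
$x\in X$. Let $Z\subset X$ be a closed subscheme containing no irreducible component of
a fiber, and let $Y\subset X$ be a closed subscheme of codimension at least $2$. There
are an affine open neighborhood $X'$ of $x$, an affine open
$S\subseteq\A^{d-1}_{V'}$, and a smooth $V'$-morphism $X'\to S$ of relative dimension
one, such that $Z\cap X'$ is quasi-finite over $S$ and $Y\cap X'$ is finite over $S$.
\end{lem}

Twists of $\sG$ by $\sG$-torsors are again forms of $\sP$. It is therefore enough to show
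that a generically trivial $\sG$-torsor $E$ is trivial. By Theorem~\ref{TH:DVR}, $E$ is
trivial over $R_{(\pi)}$. So it has a section $e$ over $R[1/z]$, for some
$z\in R\setminus\pi R$. We show that any $\sG$-torsor with such a section is trivial.

\medskip
\noindent\emph{Reduction 1.} We may assume that $R$ is a local ring of a smooth affine
$V$-scheme.

\begin{proof}
By Popescu's theorem \cite[Tag 07GC]{SP}, $R$ is a filtered colimit of such local rings
along local homomorphisms. The objects $T$, $E$, $z$ and $e$ descend to one of them, and
there $z$ is not divisible by $\pi$.
\end{proof}

\noindent\emph{Reduction 2.} We may assume that $\kappa$ is infinite and that
$R=\cO_{X,x}$, where $X$ is integral, smooth and affine over a DVR $V'\supseteq V$ with
uniformizer $\pi$, and $\sG$ is pulled back from $V'$.

\begin{proof}
By Corollary~\ref{CR:variables}, we may replace $R$ by $R(t_1,\dots,t_N)$. This ring is
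again as in~\ref{SS:setting}, and $z$ is still not divisible by $\pi$. Apply
Lemma~\ref{LM:constant}.
\end{proof}

If $X$ has relative dimension $0$ over $V'$, then $z$ is a unit and we are done. So
assume that the relative dimension is positive. After shrinking $X$ around $x$, the
objects $E$, $z$ and $e$ are defined over $X$, and the divisor $Z=\{z=0\}$ contains no
component of $X_\pi$. Then $E$ is a torsor framed off $Z$.

By Lemma~\ref{LM:contract}, $E$ has a contraction outside a closed subset
$Y\subseteq Z$ of codimension at least $2$ in $X$. The set $Z_\pi$ also has codimension
at least $2$, so we may enlarge $Y$ to contain it. Take $X'\to S$ as in
Lemma~\ref{LM:presentation}, and put
\[
C=X'\times_S\Spec R .
\]
This is a smooth affine $R$-curve, with the diagonal section $s$.

The pullbacks of $\sG$ to $C$ from $X'$ and from $R$ coincide, since both come from $V'$.
The pullbacks of $Z$, $Y$ and $E$ from $X'$ to $C$ therefore satisfy the hypotheses of
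Corollary~\ref{CR:curve}. Hence $E=s^*E_C$ is trivial over $R$. \qed

\subsection{Remarks}

\begin{remark}
Let $R$ be a regular local ring containing a field, let $k$ be the prime field, and let
$\pi\in\fm\setminus\fm^2$. Then $R$ is geometrically regular over
$V=k[\pi]_{(\pi)}$. So Theorem~\ref{TH:main} applies along any regular divisor of $R$. For
an unramified regular local ring of mixed characteristic, take $V=\Z_{(p)}$.
\end{remark}

\begin{remark}
Lemma~\ref{LM:constant} and its proof remain valid over a field in place of $V$, with
$V'$ an infinite field. Take for $H$ the automorphism group of a split semisimple group.
Together with Corollary~\ref{CR:variables}, the lemma then reduces
Conjecture~\ref{CJ:GS}, for semisimple groups over local rings of smooth schemes, to
groups defined over the base. In particular, these cases of \cite{FP,Pa} follow from the
constant case \cite{CTO,Ra}, and the corresponding cases of \cite{Li} follow from
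\cite{GL}. We have not found this reduction in the literature.
\end{remark}

\section{Tamely Ramified Regular Local Rings}\label{SE:tame}

Liu's theorem \cite[Th.~1.2]{Li} states that Conjecture~\ref{CJ:GS} holds for noetherian
semilocal rings which are flat and geometrically regular over a Dedekind ring. In the
next theorem, the unit $u$ need not have an $e$-th root in $R$, and $R$ need not be
geometrically regular over any Dedekind subring. An example is the localization of
$\Z[x,u]/(ux^2-p)$ at $(x,u-1)$, for an odd prime $p$.

\begin{thm}\label{TH:tame}
Let $(R,\fm)$ be a regular local ring with fraction field $K$ and residue characteristic
$p>0$. Assume that $p=ux^e$ with $u\in R^\times$, $x\in\fm\setminus\fm^2$ and $p\nmid e$.
Then $\HH(R,G)\to\HH(K,G)$ is injective for every reductive group scheme $G$ over $R$.
\end{thm}

\begin{proof}
By twisting, it is enough to show that generically trivial torsors are trivial. By
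Corollary~\ref{CR:variables}, it is enough to do so over $R(t)$. By Liu's theorem, it
then suffices to find a DVR over which $R(t)$ is geometrically regular.

Put $v=ut^e$ and $y=x/t$ in $R(t)$, so that $vy^e=p$. The residue of $v$ is
transcendental over $\F_p$. We thus obtain a local homomorphism
\[
V'=\Z[v]_{(p)}[y]/(y^e-p/v)\longrightarrow R(t).
\]
The polynomial $y^e-p/v$ is Eisenstein. So $V'$ is a DVR with uniformizer $y$ and residue
field $\F_p(v)$.

The homomorphism is flat, because $R(t)$ is a domain and $y\neq0$. Its generic fiber is
regular over a field of characteristic $0$. Its closed fiber $(R/x)(t)$ is a
localization of
\[
\big((R/x)\otimes_{\F_p}\F_p(v)\big)[t]/(t^e-v/u).
\]
As $p\nmid e$, this algebra is \'etale over $(R/x)\otimes_{\F_p}\F_p(v)$. The latter is
geometrically regular over $\F_p(v)$, since $R/x$ is regular and $\F_p$ is perfect.
\end{proof}

\section{A Counterexample}\label{SE:counter}

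Let $k$ be a perfect field of characteristic not $2$, and let $D$ be a quaternion
division algebra over $k$. For instance, one can take $k=\mathbb{R}$ and Hamilton's
quaternions. In this section $R=k[[t]]$ and $K=k((t))$.

Fix an orthogonal involution on $D$, and let $x\mapsto x^*$ be the associated conjugate
transposition on matrices over $D((t))$. Let $m=m_1+m_2$ with $m_1,m_2\geq1$. Writing
matrices in blocks of sizes $m_1$ and $m_2$, consider the order and the involution
\[
\Lambda=\left\{\begin{bmatrix}a&tb\\c&d\end{bmatrix}:
a,b,c,d\text{ have entries in }D[[t]]\right\},
\qquad
\begin{bmatrix}a&tb\\c&d\end{bmatrix}^{\sigma}
=\begin{bmatrix}a^*&tc^*\\b^*&d^*\end{bmatrix}.
\]
The order $\Lambda$ is hereditary. The involution $\sigma$ is orthogonal, being adjoint
to the hermitian form $\mathrm{diag}(1_{m_1},t\cdot1_{m_2})$.

Let $\sG$ be the neutral component of the unitary group scheme $\uU(\Lambda,\sigma)$. By
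\cite[Cor.~6.3]{BF}, it is a parahoric group scheme of the special orthogonal group
$G=\mathbf{SO}(\Lambda_K,\sigma)$. For $m\geq3$, the group $G$ is absolutely almost
simple of type $D_m$.

\begin{thm}\label{TH:counter}
There is a nontrivial $\sG$-torsor over $R$ which is trivial over $K$.
\end{thm}

\begin{proof}
For $i=1,2$, let $\mathbf{O}_i$ be the orthogonal group of $(\mathrm{M}_{m_i}(D),*)$ over
$k$. Let $\mathbf{O}_i^+$ and $\mathbf{O}_i^-$ be its components of reduced norm $1$ and
$-1$, respectively. Put
\[
L=\mathbf{O}_1^+\times\mathbf{O}_2^+,\qquad
\Theta=\mathbf{O}_1^-\times\mathbf{O}_2^- .
\]
Then $\Theta$ is an $L$-torsor over $k$. It has no $k$-point, because an algebra with
orthogonal involution has an isometry of reduced norm $-1$ only if it is split
\cite[\S2.6]{Kn}. (For $k=\mathbb{R}$ this is clear, since reduced norms over the
quaternions are nonnegative.)

The block diagonal matrices give a homomorphism $L_R\to\sG$. Let
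\[
E=\Theta_R\times^{L}\sG .
\]
Sending a matrix in $\Lambda$ to the residues of its blocks $a$ and $d$ is a
homomorphism of algebras with involution. Since $\sG_k$ is connected, it induces a
retraction $\sG_k\to L$. This retraction carries $E_k$ to $\Theta$. Hence $E$ is
nontrivial.

On the other hand, a block diagonal matrix coming from $\Theta$ is an isometry for
$\sigma$, and its reduced norm is $(-1)(-1)=1$. We therefore have an $L_K$-equivariant
morphism $\Theta_K\to G$. It extends to a $G$-equivariant morphism $E_K\to G$, so $E_K$
is trivial.
\end{proof}

\begin{remark}
The torsor $E$ is nontrivial over the residue field, so it stays nontrivial over
$k[[t,x_2,\dots,x_d]]$. Thus Theorem~\ref{TH:main} fails in every dimension if ``simply
connected'' is omitted. The torsor under $\uU(\Lambda,\sigma)$ induced by $E$ is trivial,
in agreement with \cite[Th.~5.3]{BF}.
\end{remark}

\end{document}
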